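# Memory Suffices for Reliable Computation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Converse theorems for noisy circuits, including the recent one based on Doeblin curves, show that a deep circuit forgets its input and conclude that it cannot compute. We prove that forgetting is the only obstruction. Consider von Neumann's model with any finite alphabet, any noise kernel, any fan-in $b\ge2$, and unrestricted fan-out. Reliable computation is possible if and only if, after some positive amount of uniform noise is added, the complementary Doeblin coefficient of arbitrarily deep circuits stays bounded away from $0$. Hence, the noise threshold for computing all functions equals the threshold for remembering one bit, and every sequence of functions with unboundedly many relevant inputs has this same threshold. Below it, computation needs only logarithmic overhead. Above it, all circuits forget at an explicit uniform rate. The proof treats a memory circuit as a black box and turns it into an OR gate of unbounded fan-in by letting the inputs modulate the noise in its layers. We give applications to probabilistic cellular automata and to large alphabets.

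## I. Introduction

Von Neumann [1] asked how much noise a circuit of bounded fan-in can tolerate while computing arbitrary functions. The known converse results [2]–[6] follow one plan. A function of many variables has an input far from the output, and a contraction inequality shows that the output is almost independent of that input. Most recently, Lee, Lu, Makur, and Singh [6, Theorem 4] carried out this plan for $q$-ary gates and general noise kernels. They used Doeblin curves to bound the complementary Doeblin coefficient of the channel from the distant input to the output.

Such arguments really bound the noise at which a circuit can *remember* one symbol. They can be sharp only if remembering is as hard as computing. This is a familiar working principle in fault tolerance (see, e.g., [7]). It holds for Boolean formulas of fan-in $2$ or of odd fan-in, because both thresholds have been calculated and they agree [8]–[11]. For circuits, neither threshold is known, and to our knowledge their equality has remained open.

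The difficulty is that a circuit which remembers need not contain any reusable error-correcting component. It starts from a perfect input, it may store that input in correlations among many wires, and it may change its encoding at every layer. We show that any such circuit can nevertheless be made to compute, at an arbitrarily small cost in noise and no cost in fan-in.

### A. Main Contributions and Outline

Section II states the main result, Theorem 1, which characterizes reliable computation by the Doeblin coefficients of deep circuits. It also states the three propositions behind the theorem. The central one builds an unbounded OR gate out of a memory circuit.

Section III gives three consequences. Memory and computation have one common threshold. Every probabilistic cellular automaton forgets its initial state above this threshold. For $q$-ary symmetric noise, the Doeblin bound of [6] becomes tight as $q\to\infty$.

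Sections IV and V contain the proofs, and the Appendix treats circuit size. We do not determine the numerical value of the threshold for Boolean circuits.

### B. Related Literature

Consider Boolean gates that err with probability $\delta$. Pippenger [2] and Feder [3] proved the first converses, for formulas and circuits respectively. Evans and Schulman [4] showed that circuits forget when $b(1-2\delta)^2<1$. Polyanskiy and Wu [5] treated additive noise using Dobrushin curves, and [6] extends their argument. The exact formula thresholds cited above come from explicit restoring gates and matching contraction estimates [8]–[11].

Passages from memory to computation are known for particular constructions. Gács and Reif [12] turned Toom's memory into a computer at small noise. Tan, Ho, and Chuang [13] studied denoising and computation thresholds as separate quantities for specific $q$-ary gates. Makur, Mossel, and Polyanskiy [14] studied memory in networks with noisy edges.

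The closest work is that of Shutty, Wootters, and Hayden [15]. They proved that random mixtures of noisy circuits compute reliably if and only if they contain a noisy negation and an *amplifier*, which is a circuit that increases the bias of independent inputs. They also deduced that reliable computation is an open condition on the noise. Proposition 2 below and our openness argument are versions of these results. Our contribution is to obtain an amplifier from the mere survival of information, and then to remove the random mixtures.

### C. Preliminaries

Logarithms are natural unless a base is shown. Let $\mathcal Q$ be an alphabet of size $q\ge2$, let $U$ be the uniform distribution on $\mathcal Q$, and let $\Phi$ be a Markov kernel from $\mathcal Q$ to a Polish space $\mathcal Y$. Fix a fan-in $b\ge2$.

We use the circuit model of [6]. A *circuit* is a finite directed acyclic graph with noiseless inputs in $\mathcal Q$. Each gate $v$ reads at most $b$ inputs or earlier wires and computes a deterministic measurable function $Z_v\in\mathcal Q$ of them. Its *wire* carries $Y_v\sim\Phi(\cdot\mid Z_v)$, with independent noise at different gates. Any number of gates may read a wire, and they all see the same value. One wire $Y_{\rm out}$ is the output.

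A *decoder* is a measurable map $d:\mathcal Y\to[-1,1]$, interpreted as the mean of a guessed sign. A circuit computes $f:\mathcal Q^n\to\{\pm1\}$ with *advantage* $\epsilon$ if the guess is correct with probability at least $\frac12+\epsilon$, i.e.,
$$f(x)\,\mathbb E[d(Y_{\rm out})]\ge2\epsilon\quad\text{for all }x.$$
We say that $\Phi$ *supports reliable computation* if one decoder and one $\epsilon>0$ serve for all $n$ and $f$. Functions with values in $\mathcal Q$ are then computed bit by bit. It suffices to treat inputs in $\{\pm1\}^n$, since a symbol can be encoded by $q$ signs, and a gate that needs one of these signs can read the symbol itself.

The complementary Doeblin coefficient of a kernel $K$ with rows $K_z$, $z\in\mathcal Q$, is $\rho(K)=1-\big(\bigwedge_zK_z\big)(\mathcal Y)$, where $\bigwedge$ denotes the greatest common component. Since $\bigwedge_zK_z\ge K_{z_0}-\sum_z(K_{z_0}-K_z)^+$ for any $z_0$, we have
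$$\max_{z,z'}\|K_z-K_{z'}\|_{\sf TV}\le\rho(K)\le(q-1)\max_{z,z'}\|K_z-K_{z'}\|_{\sf TV}.\tag{1}$$

Let $\kappa$ be the largest TV distance between two rows of $\Phi$, and assume $\kappa>0$. For $t\in[0,1]$, define
$$\Phi_t(\cdot\mid z)\triangleq(1-t)\,\Phi(\cdot\mid z)+\frac tq\sum_{z'\in\mathcal Q}\Phi(\cdot\mid z').$$
This kernel replaces the symbol by a uniform one with probability $t$ and then applies $\Phi$. If $\Phi$ is the identity, then $\Phi_t$ is the $q$-ary symmetric channel. For $q=2$, this is von Neumann's noise with $\delta=t/2$.

## II. Main Results on Memory and Computation

### A. Characterization of Reliable Computation

**Definition 1** (Memory at Depth $L$). A circuit with a single input has *height at least $L$* if every directed path from the input to the output contains at least $L$ gates. Let $\rho_L(\Phi)$ be the supremum of $\rho(K)$ over the input-output kernels $K$ of all such circuits with noise $\Phi$. This is non-increasing in $L$, and we denote its limit by $\rho_\infty(\Phi)$.

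The proof of [6, Theorem 4] gives an upper bound on $\rho_\infty$. Our main result shows that this quantity decides whether computation is possible.

**Theorem 1** (Equivalence of Memory and Computation). *There is a constant $C$, depending only on $q$ and on a positive lower bound for $\kappa$, such that the following are equivalent:*

*a) $\Phi$ supports reliable computation.*

*b) $\rho_\infty(\Phi_\eta)>0$ for some $\eta\in(0,1)$.*

*c) For some $\eta\in(0,1)$ and some $L\ge2$,*
$$\rho_L(\Phi_\eta)>C\,\eta^{-6/5}(\log L)^{-1/5}.$$

*d) With a fixed decoder and a fixed advantage, every function that has a noiseless circuit of $s\ge2$ two-input NAND gates is computed by $O(s\log s)$ gates with noise $\Phi$.*

Theorem 1 is proved in Section IV-D. By Part c), a single finite circuit that remembers well enough certifies that all functions can be computed.

### B. From Memory to Unbounded Disjunction

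Choose two symbols whose rows in $\Phi$ are at TV distance $\kappa$, and identify them with $\pm1$. A *sign gate* is a gate that takes only these two values. By the Hahn decomposition, there is a map $r:\mathcal Y\to\{\pm1\}$ such that every sign gate satisfies
$$\mathbb E[r(Y)\mid Z]=a+\kappa Z\tag{2}$$
for a constant $a\in[-1,1]$.

A *random circuit* is a finitely supported distribution over circuits. Let $\mathcal K_n$ be the set of functions $x\mapsto\mathbb E[Z_{\rm out}]$ on $\{\pm1\}^n$ that arise from random circuits with noise $\Phi$ whose output gate is a sign gate. This set is convex and symmetric, and it contains $1,x_1,\dots,x_n$.

**Definition 2** (Cost). The *cost* of $g:\{\pm1\}^n\to\mathbb R$ is
$$\|g\|\triangleq\inf\{s>0:g/s\in\mathcal K_n\}.$$
Let $S_n$ be the largest cost of a function with values in $\{\pm1\}$. By convexity, every function with values in $[-1,1]$ has cost at most $S_n$.

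Cost measures the attenuation with which $g$ can be produced, irrespective of circuit size. Throughout, let
$$D\triangleq\frac5{\kappa^2},\qquad\gamma\triangleq\frac{\eta\kappa^2}{2q^2}.$$

**Proposition 1** (Disjunction From Memory). *Suppose a circuit of height at least $L$ with noise $\Phi_\eta$ has two output laws at TV distance $\nu>0$. Let $n\ge1$ satisfy $D^n\le L$, let $N\ge1$, and let $B_1,\dots,B_m:\{\pm1\}^n\to\{0,1\}$ satisfy $B_i/N\in\mathcal K_n$. Put $J=\lceil N/\gamma\rceil$ and $M=L^{1/(2J)}$. Then*
$$\Big\|\log_M\Big(1+\frac{M-1}m\sum_{i=1}^mB_i\Big)\Big\|\le\frac{22N}{\gamma\nu}.$$

Proposition 1 is proved in Section IV-A. As $L\to\infty$, the function inside the norm tends to $B_1\vee\dots\vee B_m$. So memory makes an OR of any number of terms cost only a constant factor, and two levels of OR gates with negations give every function.

The proof assigns each layer of the memory circuit a random noise level on a ladder with $J$ steps, whose top level erases the memory. An active $B_i$ raises some layers by one step. The levels have a geometric tail, so raising a small fraction of the layers has almost the same effect as raising all of them. This is the max-stability of exponential tails. The construction was also suggested by Gowers's stabilization theorem for Lipschitz functions on $c_0$ [16], although we do not use that theorem.

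### C. Amplification and Derandomization

For $\phi\in\mathcal K_n$ and $|\mu|\le1$, let $\phi[\mu]$ be the mean of $\phi$ when its arguments are independent signs with mean $a+\kappa\mu$.

**Proposition 2** (Amplification, cf. [15]). *If $\phi[\mu]-\phi[-\mu]>4D\mu$ for some $n$, some $\phi\in\mathcal K_n$, and some $\mu\in(0,1]$, then $S_m<1/(D\mu)$ for all $m$.*

**Proposition 3** (Derandomization). *If $\sup_mS_m<\infty$, then there are $\alpha\in[-1,1]$ and $\zeta>0$ such that every $f:\{\pm1\}^m\to\{\pm1\}$ has a non-random circuit satisfying*
$$f(x)\big(\mathbb E[r(Y_{\rm out})]-\alpha\big)\ge\zeta\quad\text{for all }x.\tag{3}$$
*If $f$ has a NAND formula of depth $\ell$, then this circuit has size $2^{O(\ell)}$.*

Propositions 2 and 3 are proved in Sections IV-B and IV-C.

## III. Main Results on Applications

Fix $\Phi$ and $b$, and define the *memory threshold*
$$t_c\triangleq\sup\{t\in[0,1):\rho_\infty(\Phi_t)>0\},\qquad\sup\varnothing\triangleq0.$$

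### A. A Single Noise Threshold

**Theorem 2** (Common Threshold). *We have $t_c\le1-1/b$, and the following hold for $t\in[0,1)$.*

1. *$\Phi_t$ supports reliable computation if and only if $t<t_c$.*
2. *If $t>t_c$, then $\rho_L(\Phi_t)\le C'(t-t_c)^{-6/5}(\log L)^{-1/5}$ for all $L\ge2$, where $C'$ depends only on $q$, $\kappa$, and $b$.*
3. *Any sequence of functions with unboundedly many relevant inputs is computable with a fixed advantage when $t<t_c$, and is not when $t>t_c$.*
4. *For binary symmetric noise, Part 1 holds with the output wire itself as the guess.*

Theorem 2 is proved in Section V-A. Part 4 is the classical setting. Thus, von Neumann's problem has a threshold $\delta_c=t_c/2$ for every fan-in, and OR, parity, and the hardest functions all become impossible there. For example, when $b=3$, this one number lies between $1/6$ and $\frac12-\frac1{2\sqrt3}$ by [8] and [4].

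### B. Probabilistic Cellular Automata

Let $\mathcal Y$ be finite. Consider an automaton on any countable set of sites. At each time, each site applies a $\mathcal Q$-valued rule to the previous states of at most $b$ sites, and passes the result through an independent copy of $\Phi_t$. The rule may depend on the site and the time.

**Corollary 1** (Forgetting in Cellular Automata). *Let $t>t_c$, and let $\Lambda$ be a finite set of sites. For any two initial configurations, the laws of the states on $\Lambda$ at time $L$ are at TV distance $O((\log L)^{-1/5})$. The implied constant depends only on $\Phi$, $b$, $t$, and $|\Lambda|$.*

Corollary 1 is proved in Section V-B. Any automaton that retains its initial state at noise $t$, in any geometry, therefore yields circuits that compute at every smaller noise level.

### C. Large Alphabets

For $q$-ary symmetric noise, $\rho(\Phi_t)=1-t$, so [6, Theorem 4] rules out computation when $b(1-t)<1$. Theorem 1 reduces the matching achievability result to the construction of a memory.

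**Corollary 2** (Tightness of the Doeblin Bound). *For $q$-ary symmetric noise and fixed $b\ge2$, the threshold for reliable computation tends to $1-1/b$ as $q\to\infty$.*

Corollary 2 is proved in Section V-C.

## IV. Proofs of Main Results on Memory and Computation

Write $\hat y\triangleq(r(y)-a)/\kappa$. Then $|\hat y|\le2/\kappa$, and sign gates satisfy $\mathbb E[\hat Y\mid Z]=Z$ by (2). We use two facts repeatedly. A randomized gate that sees its arguments only through $r$ is a finite mixture of deterministic gates, so random circuits may contain it. Also, a sign $r(Y)$ may be substituted for an input of a circuit, because wires, like inputs, can be read by any number of gates without further noise.

### A. Proof of Disjunction From Memory

We begin with two lemmata.

**Lemma 1** (Growth of Costs). *Cost is a norm, and $\|g\|<1$ implies $g\in\mathcal K_n$. Moreover, $S_0=1$ and $S_n\le DS_{n-1}$.*

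*Proof.* Given $g,g'\in\mathcal K_n$, take independent random circuits for them, with output wires $Y$ and $Y'$. A sign gate with conditional mean $\kappa^2\hat Y\hat Y'/4$ shows that $\kappa^2gg'/4\in\mathcal K_n$.

Any $h:\{\pm1\}^n\to[-1,1]$ equals $h_0+x_nh_1$, where $h_0$ and $h_1$ are $[-1,1]$-valued functions of the first $n-1$ variables. Hence, $\|h\|\le(1+4/\kappa^2)S_{n-1}\le DS_{n-1}$. So the bounded, convex, symmetric set $\mathcal K_n$ is absorbing, and the remaining claims follow. ∎

The next lemma lets a computed signal modulate the noise at a gate without increasing fan-in.

**Lemma 2** (Controlled Noise). *Let a gate compute $Z\in\mathcal Q$ from at most $b$ arguments. Let $g\in\mathcal K_n$, $t\in[\eta,1]$, and $0\le s\le\gamma$, with $t+sg(x)\in[0,1]$ for all $x$. There is a random circuit with noise $\Phi$, reading these arguments and $x$, whose output wire has conditional law $\Phi_{t+sg(x)}(\cdot\mid Z)$.*

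*Proof.* With probability $1-t$, keep the original gate. Otherwise, draw $z\sim U$ and use the following three components.

1. A sign gate reads the original arguments and computes $2\cdot\mathbf 1\{Z=z\}-1$. Call its wire $Y'$.
2. A fresh random circuit for $g$ produces a wire $Y''$.
3. A gate reads $Y'$ and $Y''$ and draws its symbol from
$$U-\frac{qs}{2t}\,\hat Y'\hat Y''\,(\delta_z-U),$$
where $\delta_z$ is the point mass at $z$.

The last expression is a probability distribution, since the coefficient of $\delta_z-U$ has magnitude at most $\frac{q\gamma}{2\eta}\cdot\frac4{\kappa^2}=\frac1q$. Because $\sum_z(\delta_z-U)=0$, we have
$$\mathbb E\big[\hat Y'\hat Y''(\delta_z-U)\big]=\frac{g(x)}q\sum_z\big(2\cdot\mathbf 1\{Z=z\}-1\big)(\delta_z-U)=\frac{2g(x)}q(\delta_Z-U).$$
So the symbol that enters $\Phi$ has law
$$(1-t)\delta_Z+tU-sg(x)(\delta_Z-U)=\big(1-t-sg(x)\big)\delta_Z+\big(t+sg(x)\big)U,$$
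as desired. ∎

*Proof of Proposition 1.* Choose inputs $z,z'$ of the memory circuit and an output event $E$ such that $\mathbb P_z(E)-\mathbb P_{z'}(E)=\nu$.

**Step 1: Layers.** For $1\le\ell\le L$, let $V_\ell$ be the set of gates whose shortest path to the output contains exactly $\ell$ gates, counting both ends. Along a path from the input to the output, this number starts at $L$ or more, ends at $1$, and drops by at most $1$ at each step. Hence, every such path meets every $V_\ell$.

Define noise levels $t_j=\eta+(1-\eta)j/J$ for $0\le j\le J$. Let $F(j_1,\dots,j_L)$ be the value of $\mathbb P_z(E)-\mathbb P_{z'}(E)$ when the gates in $V_\ell$ have noise $\Phi_{t_{j_\ell}}$ and all other gates have noise $\Phi_\eta$. Then
$$|F|\le1,\qquad F(0,\dots,0)=\nu,\qquad F=0\ \text{ if some }j_\ell=J.\tag{4}$$
The last identity holds because $t_J=1$, so the wires of that layer ignore their arguments.

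For $\lambda\in[0,M]$, let $\pi_\lambda$ be the distribution on $\{0,\dots,J\}$ with
$$\pi_\lambda(\{j,\dots,J\})=\lambda M^{-j},\qquad1\le j\le J.$$
Let $\psi(\lambda)$ be the mean of $F$ when $j_1,\dots,j_L$ are independent with law $\pi_\lambda$. Using (4), a union bound, and $M^J=\sqrt L$, we obtain
$$|\psi(\lambda)-\nu|\le\frac{2L\lambda}M,\qquad\text{and}\qquad|\psi(\lambda)|\le(1-L^{-1/2})^L\le\frac1L\ \text{ if }\lambda\ge1.\tag{5}$$

**Step 2: Modulating the layers.** Put
$$p(x)=\frac1m\sum_{i=1}^mB_i(x),\qquad R(x)=1+(M-1)p(x)\in[1,M].$$
We claim that
$$x\mapsto\psi(\lambda R(x))\ \text{ belongs to }\mathcal K_n\text{ for every }\lambda\in[0,1].\tag{6}$$

Independently for each $\ell$, draw $I_\ell$ uniformly from $\{1,\dots,m\}$, and draw an independent $G_\ell\in\{-1,0,\dots,J\}$ with $\mathbb P(G_\ell\ge j)=\lambda M^{-j}$ for $0\le j\le J$. Let $j_\ell(x)$ be $G_\ell+B_{I_\ell}(x)$, truncated to $\{0,\dots,J\}$.

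Now apply Lemma 2 to every gate of the memory circuit, with fresh randomness at each gate.

- For gates in $V_\ell$ with $0\le G_\ell<J$, use $t=t_{G_\ell}$, $g=B_{I_\ell}/N$, and $s=N(1-\eta)/J\le\gamma$.
- For gates in $V_\ell$ with $G_\ell=J$, use $t=1$ and $s=0$.
- For all remaining gates, use $t=\eta$ and $s=0$.

Given $x$ and all the pairs $(G_\ell,I_\ell)$, the result simulates the memory circuit with noise level $t_{j_\ell(x)}$ on $V_\ell$. Append a sign gate that equals $+1$ exactly on $E$. With probability $\frac12$, fix the input of the memory circuit to $z$. Otherwise, fix it to $z'$ and negate the appended gate. The output gate then has mean $\mathbb E[F(j_1(x),\dots,j_L(x))]$.

For fixed $x$, the variables $j_\ell(x)$ are independent, and for $1\le j\le J$,
$$\mathbb P(j_\ell(x)\ge j)=(1-p(x))\lambda M^{-j}+p(x)\lambda M^{-(j-1)}=\lambda R(x)M^{-j}.$$
So their common law is $\pi_{\lambda R(x)}$, which proves (6).

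**Step 3: Averaging over scales.** We know $\psi$ only near the two ends of its domain. Averaging over $\log\lambda$ removes the need to know more. Define
$$f(x)=\frac1{2\log L}\int_{L^{-2}}^1\psi(\lambda R(x))\frac{d\lambda}\lambda,\qquad f_0=\frac1{2\log L}\int_{L^{-2}}^1\psi(\lambda)\frac{d\lambda}\lambda.$$
By (6), $\|f_0-f\|\le2$. Moreover,
$$f_0-f(x)\overset{(a)}=\frac1{2\log L}\int_1^{R(x)}\big(\psi(u/L^2)-\psi(u)\big)\frac{du}u\overset{(b)}=\frac{\nu\log_MR(x)+e(x)}{4J},$$
with $|e(x)|\le3/L$. Here, (a) holds by a change of variables, and (b) holds by (5), $R\le M$, and $2\log L=4J\log M$.

Lemma 1 gives $\|e\|\le3D^n/L\le3$. Therefore,
$$\|\log_MR\|\le\frac{8J+3}\nu\le\frac{11J}\nu\le\frac{22N}{\gamma\nu},$$
as desired. ∎

### B. Proof of Amplification

*Proof of Proposition 2.* We use induction on $m$. The hypothesis forces $4D\mu<2$, which settles the case $m=0$.

Suppose $S_{m-1}<1/(D\mu)$, and let $h:\{\pm1\}^m\to\{\pm1\}$. By Lemma 1, $\mu h\in\mathcal K_m$. Take $n$ independent random circuits for $\mu h$, and feed the signs $r(Y_i)$ of their output wires into a random circuit for $\phi$. By (2), this realizes
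$$\phi[\mu h(x)]=\frac{\phi[\mu]+\phi[-\mu]}2+\frac{\phi[\mu]-\phi[-\mu]}2\,h(x).$$
The left side and the constant term each have cost at most $1$. Hence, $\|h\|\le4/(\phi[\mu]-\phi[-\mu])<1/(D\mu)$. ∎

### C. Proof of Derandomization

We sample $k$ circuits from a mixture, as in Newman's theorem [17], and average their outputs with a non-random circuit. Averaging attenuates the signal polynomially in $k$, whereas the sampling fails with probability exponentially small in $k$.

*Proof of Proposition 3.* If $\kappa=1$, then sign gates are read without error and the claim is immediate. So assume $\kappa<1$. By exchanging the names of the two signs and negating $r$ if necessary, assume $a\ge0$. Choose $\Delta\in(0,1)$ such that $\Delta h\in\mathcal K_m$ for all $m$ and all $h:\{\pm1\}^m\to\{\pm1\}$.

**Step 1: An averaging circuit.** Let $k=2^j$, and suppose we are given the wires of $k$ independent sign gates with means $m_1,\dots,m_k$. Pass each wire through a chain of $s$ gates that compute $r$ of their argument. By (2), the means become $c_s+\kappa^sm_i$ for a constant $c_s\in[-1,1]$. Feed the results into a complete binary tree of AND gates, which also read their arguments through $r$.

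The mean of the root is a multi-affine function $H:[-1,1]^k\to[-1,1]$ of the means at the leaves. Hence, its second partial derivatives have magnitude at most $1$. If the children of an AND gate have means $u$ and $u'$, then the derivative of its mean with respect to $u$ is
$$\frac{\kappa(1+a+\kappa u')}2\ge\kappa_0\triangleq\frac{\kappa(1-\kappa)}2.$$
By symmetry, all first partial derivatives of $H$ at $(c_s,\dots,c_s)$ are therefore equal to one number $w\ge\kappa_0^j$.

Take the least $s$ such that $\kappa^s\le\Delta\kappa_0^j/(4k)$. Put $c=H(c_s,\dots,c_s)$ and $\beta=wk\kappa^s$. By Taylor's theorem, the mean $m_{\rm out}$ of the root satisfies
$$\Big|m_{\rm out}-c-\frac\beta k\sum_{i=1}^km_i\Big|\le\frac{k^2\kappa^{2s}}2\le\frac{\beta\Delta}8.\tag{7}$$
The minimality of $s$ gives $\beta\ge\kappa\Delta\kappa_0^{2j}/4$, so $1/\beta$ is bounded by a polynomial in $k$.

Say that a circuit *represents* $f$ if its output is a sign gate whose mean $m(x)$ satisfies $f(x)(m(x)-c)\ge\beta\Delta/2$ for all $x$. This is (3) with $\alpha=a+\kappa c$ and $\zeta=\kappa\beta\Delta/2$. Applying (7) with all $m_i=1$ and with all $m_i=-1$ gives $1-|c|\ge\beta\Delta/2$. Hence, variables and constants are represented by single gates.

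**Step 2: A NAND step.** Let $n=\lceil8/\zeta^2\rceil$. Define a function $h$ of two groups of $n$ signs as follows: compare the average of each group with $\alpha$, and take the NAND of the two results. Let $\mathsf C$ be a random circuit for $\Delta h$.

For a realization of $\mathsf C$, let $P_{\mathsf C}(u_1,u_2)$ be the mean of its output gate when its inputs are independent and those in group $i$ have mean $a+\kappa u_i$. This function is $n$-Lipschitz in each variable on $[-1,1]^2$.

Draw independent realizations $\mathsf C_1,\dots,\mathsf C_k$. At each point of a grid with spacing at most $\Delta/(32n)$, Hoeffding's inequality shows that the average of the $P_{\mathsf C_i}$ is within $\Delta/8$ of $\mathbb EP_{\mathsf C}$, except with probability at most $2e^{-k\Delta^2/128}$. The grid needs only $O(n^2/\Delta^2)$ points, which is polynomial in $k$. So we may fix a large $k$ and realizations for which this holds at all grid points. The Lipschitz bound then gives
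$$\Big|\frac1k\sum_{i=1}^kP_{\mathsf C_i}-\mathbb EP_{\mathsf C}\Big|\le\frac\Delta4\quad\text{on }[-1,1]^2.\tag{8}$$

Now suppose two circuits represent $f_1$ and $f_2$, with means $u_1(x)$ and $u_2(x)$, and let $f=\mathrm{NAND}(f_1,f_2)$. Give each $\mathsf C_i$ its own $n$ copies of each of these circuits, and feed the $k$ outputs into the averaging circuit.

Each comparison in $h$ errs with probability at most $e^{-n\zeta^2/2}<1/50$. Hence, $f\cdot\mathbb EP_{\mathsf C}(u_1,u_2)\ge7\Delta/8$. The $k$ outputs are independent given $x$, so (7) and (8) yield
$$f(x)\big(m_{\rm out}(x)-c\big)\ge\beta\Big(\frac{7\Delta}8-\frac\Delta4-\frac\Delta8\Big)=\frac{\beta\Delta}2.$$
Thus, the new circuit represents $f$. Its size is at most a constant times the sum of the two previous sizes. Induction over a NAND formula completes the proof. ∎

### D. Proof of the Characterization

We first record the standard counting argument behind the converses in [2]–[6].

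**Lemma 3** (Computation Requires Memory). *If a function with at least $b^L$ relevant inputs is computed with advantage $\epsilon$ under noise $\Phi$, then $\rho_L(\Phi)\ge2\epsilon$.*

*Proof.* Fewer than $b^L$ inputs have a path to the output that contains fewer than $L$ gates. Choose a relevant input with no such path, and fix the other inputs so that the function still depends on it. The resulting circuit has height at least $L$, and two of its output laws are at TV distance at least $2\epsilon$. Now apply (1). ∎

*Proof of Theorem 1.* Let $\mathrm{Thr}_n$ be the function of $n$ signs that equals $+1$ when their average is at least $a$, and $-1$ otherwise. The implications b) ⇒ c) and d) ⇒ a) are immediate.

**c) ⇒ d):** By (1), some circuit of height at least $L$ with noise $\Phi_\eta$ has two output laws at a TV distance $\nu$ satisfying
$$\log L\ge\Big(\frac C{q-1}\Big)^5\eta^{-6}\nu^{-5}.\tag{9}$$
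Set
$$N=\frac{46}{\gamma\nu},\qquad S=\frac{5000}{(\gamma\nu)^2},\qquad\mu=\frac1{4DS},\qquad n=\Big\lceil\frac3{(\kappa\mu)^2}\Big\rceil.$$
Up to constants depending on $q$ and $\kappa$, we have $n=O((\eta\nu)^{-4})$, and both $N$ and $\log n$ are $O((\eta\nu)^{-1})$. So for sufficiently large $C$, (9) implies
$$\log L\ge\max\Big\{n\log D,\ \frac{16n\log n}\gamma,\ \frac{8Nn}\gamma\Big\}.\tag{10}$$
We apply Proposition 1 twice to show that $S_n<S$.

*First application: points.* Fix $w\in\{\pm1\}^n$, and let $B_i=(1-w_ix_i)/2\in\mathcal K_n$. For non-empty $I\subseteq[n]\triangleq\{1,\dots,n\}$, let $O_I=\bigvee_{i\in I}B_i$, and put $T=\|O_{[n]}\|$. Fixing $x_i=w_i$ for $i\notin I$ shows that $\|O_I\|\le T$.

Use Proposition 1 with $1$ in place of $N$. By (10), the corresponding $M$ satisfies $\log M\ge4n\log n$. Let $\sigma=\sum_iB_i$ and $R=1+(M-1)\sigma/n$. Frullani's integral gives
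$$\log R=\int_0^\infty(1-e^{-u\sigma})\,e^{-un/(M-1)}\frac{du}u.$$
The factor $1-e^{-u\sigma}$ is the mean of $O_I$, with $O_\varnothing=0$, when each index joins $I$ independently with probability $1-e^{-u}$. Therefore,
$$\log R=\sum_{I\ne\varnothing}c_IO_I\qquad\text{with }c_I\ge0.$$
Evaluating where all $B_i=1$ gives $\sum_Ic_I=\log M$. Evaluating where only $B_i=1$ gives $\sum_{I\ni i}c_I\ge\log(M/n)$. Hence, $\sum_{I\not\ni i}c_I\le\log n$ for each $i$, and so $\sum_{I\ne[n]}c_I\le n\log n$. By the triangle inequality,
$$\|\log R\|\ge(\log M-2n\log n)\,T\ge\frac{T\log M}2.$$
Proposition 1 now gives $T\le44/(\gamma\nu)$. The indicator of $\{w\}$ is $1-O_{[n]}$, so its cost is less than $N$.

*Second application: sets.* Let $A\subseteq\{\pm1\}^n$ be non-empty, and let the $B_i$ be the indicators of its points. Use Proposition 1 with the value of $N$ above. By (10), the new $M$ satisfies $\log M\ge2n$. The function in Proposition 1 is the indicator $\mathbf 1_A$ multiplied by
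$$\log_M\Big(1+\frac{M-1}{|A|}\Big)\ge1-\frac{n\log2}{\log M}\ge\frac12.$$
Hence, $\|\mathbf 1_A\|\le44N/(\gamma\nu)$, and so $S_n\le1+88N/(\gamma\nu)<S$.

*Conclusion.* In particular, $\phi=\mathrm{Thr}_n/S$ belongs to $\mathcal K_n$. By Hoeffding's inequality,
$$\phi[\mu]-\phi[-\mu]\ge\frac2S\big(1-2e^{-n\kappa^2\mu^2/2}\big)\ge\frac2S\big(1-2e^{-3/2}\big)>\frac1S=4D\mu.$$
Propositions 2 and 3 give (3) for every function. This is reliable computation with the decoder $(r-\alpha)/2$. The size bound in d) follows from Proposition 3 by the construction in the Appendix.

**a) ⇒ b):** Let $d$ be the decoder and $\epsilon$ the advantage, and put $\mu=\epsilon/(2D)$. Run a circuit for $\mathrm{Thr}_n$ on independent signs with mean $a+\kappa\mu$, and on independent signs with mean $a-\kappa\mu$. For large $n$, the two means of $d(Y_{\rm out})$ differ by more than $2\epsilon=4D\mu$. Some $\{\pm1\}$-valued function of $Y_{\rm out}$ achieves at least the same difference. Appending it as a gate gives a finite circuit that satisfies the hypothesis of Proposition 2.

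Replace $\Phi$ by $\Phi_\eta$, keeping this circuit, the two symbols, and $r$. The constants $a,\kappa,D$ and the output means are continuous in $\eta$, so the strict inequality persists for small $\eta>0$. By Propositions 2 and 3, $\Phi_\eta$ supports reliable computation. Lemma 3, applied to parity functions, gives $\rho_\infty(\Phi_\eta)>0$. ∎

## V. Proofs of Main Results on Applications

### A. Proof for the Common Threshold

*Proof of Theorem 2.* Couple the $q$ runs of a circuit with noise $\Phi_t$ by using the same replacement decisions, replacement symbols, and channel randomness in all of them. If the height is at least $L$, then the outputs agree unless some path of $L$ gates ending at the output has no replacement. The coupling characterization of Doeblin coefficients [6, Proposition 1] says that $\rho$ is the least possible probability of disagreement. Hence, $\rho_L(\Phi_t)\le b^{L-1}(1-t)^L$, and so $t_c\le1-1/b$.

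**Part 1:** For $t<t'<1$, we have $\Phi_{t'}=(\Phi_t)_\eta$ with $\eta=(t'-t)/(1-t)$. By Theorem 1, $\Phi_t$ supports reliable computation if and only if $\rho_\infty(\Phi_{t'})>0$ for some $t'>t$. This is equivalent to $t<t_c$.

**Part 2:** By Part 1, statement c) of Theorem 1 fails for $\Phi_{t_c}$. Two rows of this kernel are at TV distance $(1-t_c)\kappa\ge\kappa/b$. Take $\eta=(t-t_c)/(1-t_c)\ge t-t_c$.

**Part 3:** This follows from Part 1 and Lemma 3.

**Part 4:** Here, $r(y)=y$, and the noise multiplies means by $\theta=1-t$. Let $t<t_c$. Let $Y_1$ be the output of a circuit satisfying (3) for $f$. Let $Y_2$ be the output of a disjoint circuit satisfying (3) for $-f$, with its last gate negated. The offsets $\alpha$ cancel, so $f\cdot\mathbb E[Y_1+Y_2]\ge2\zeta$.

Let $Y_0$ be the end of a separate chain of identity gates that starts at a constant. Use noisy gates to form $Y_0Y_1$ and $Y_0Y_2$, then the AND of these two wires, and finally the product of the result with $Y_0$. Since $\mathrm{AND}(u,v)=(u+v+uv-1)/2$, the final wire has conditional mean
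$$\frac{\theta^3}2(Y_1+Y_2)+\frac{\theta^2}2\,Y_0\,(\theta^2Y_1Y_2-1).$$
Thus, $f\cdot\mathbb E[Y_{\rm out}]\ge\theta^3\zeta-|\mathbb EY_0|$. This is at least $\theta^3\zeta/2$ for a chain of sufficiently large constant length. ∎

### B. Proof for Cellular Automata

*Proof of Corollary 1.* Unroll the first $L$ steps of the automaton, keeping only the ancestors of $\Lambda$. Let the gates at time $1$ read a single input that selects between the two initial configurations.

Fix a pattern $y\in\mathcal Y^\Lambda$. Its indicator is a function of $|\Lambda|$ signs, each determined by one wire. By Lemma 1 for the kernel $\Phi_t$, we may append a random circuit whose output gate has mean $\frac12D^{-|\Lambda|}$ times this indicator. Every realization has height at least $L$. By (1) and (2), the two probabilities of $y$ therefore differ by at most $4D^{|\Lambda|}\rho_L(\Phi_t)/\kappa$, where $D$ and $\kappa$ refer to $\Phi_t$. Summing over $y$ and applying Theorem 2, Part 2 completes the proof. ∎

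### C. Proof for Large Alphabets

*Proof of Corollary 2.* By Theorem 2, it suffices to fix $0<t<1-1/b$ and show that $\rho_\infty(\Phi_t)>0$ for large $q$. We use a third symbol to signal errors, as in [13]. Let each gate output $+1$ if some argument is $+1$ and none is $-1$. Let it output $-1$ in the opposite case, and the third symbol otherwise.

Consider a complete $b$-ary tree of such gates whose leaves all read the input. Put $\theta=1-t$, and let $u$ and $v$ be the probabilities that a wire carries $+1$ and $-1$. From one level to the next, $(u,v)\mapsto\Theta(u,v)+(t/q,t/q)$, where
$$\Theta(u,v)=\theta\Big((1-v)^b-(1-u-v)^b,\ (1-u)^b-(1-u-v)^b\Big).$$
The map $u\mapsto\theta(1-(1-u)^b)$ is increasing and strictly concave, with slope $b\theta>1$ at $0$. Hence, the $\Theta$-orbit of $(1,0)$ converges to a point $(u_*,0)$ with $u_*>0$ and $b\theta(1-u_*)^{b-1}<1$.

The Jacobian of $\Theta$ at this point is triangular, with both diagonal entries equal to $b\theta(1-u_*)^{b-1}$. So $\Theta$ is a contraction near $(u_*,0)$ in a suitable norm. For large $q$, the perturbed orbit therefore enters and remains in a neighborhood on which $u-v\ge u_*/2$. Changing the input from $+1$ to $-1$ exchanges $u$ and $v$. Hence, $\rho_\infty(\Phi_t)\ge u_*/2$. ∎

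## VI. Conclusion

We showed that the Doeblin coefficients of deep circuits characterize reliable computation for every finite alphabet, noise kernel, and fan-in $b\ge2$. To locate the threshold, converse arguments lose nothing by tracking a single input, and constructions need only store a single bit.

Three questions remain, besides the value of the Boolean threshold. First, we expect forgetting above $t_c$ to be exponentially fast, but we proved only a logarithmic rate. Second, computation is impossible at $t_c$, but we do not know whether memory can survive there. Third, our proof compares kernels that differ by a uniform replacement of symbols. It does not establish equality of the two thresholds along other families, such as Gaussian noise of varying variance.

## Appendix: Logarithmic Overhead

We derive statement d) of Theorem 1 from Proposition 3, using von Neumann's bundles [1] and Pippenger's expander wiring [18]. Note that (3) forces $|\alpha|+\zeta\le1$.

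For every $\lambda>0$, there is a degree $k$ with the following property. For every perfect square $w$, some $k$-regular multigraph on $w$ vertices has a normalized adjacency matrix of norm at most $\lambda$ on mean-zero vectors. Powers of the Margulis–Gabber–Galil graphs are examples [19]. Fix such a family with $\lambda^2=\zeta^3/128$.

Represent each node of the noiseless circuit by a *bundle* of $w$ signs. A bundle is *good* for the value $\sigma$ if its average $\bar r$ satisfies $\sigma(\bar r-\alpha)\ge\zeta/2$. Input bundles consist of $w$ copies of the input, so they are good.

To simulate a NAND gate, attach a separate circuit to each vertex of the graph. It reads the $k$ neighboring signs in each of the two incoming bundles. In the sense of (3), it computes the function that compares each of the two local averages with $\alpha$ and takes the NAND of the results. This circuit has constant size. The signs $r(Y)$ of the $w$ output wires form the new bundle.

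Suppose both incoming bundles are good. By Chebyshev's inequality, each comparison is wrong on at most a fraction $4\lambda^2/\zeta^2=\zeta/32$ of the vertices. So, for the correct value $\sigma$, the conditional mean of $\sigma(\bar r-\alpha)$ is at least
$$\Big(1-\frac\zeta{16}\Big)\zeta-\frac{2\zeta}{16}\ge\frac{3\zeta}4.$$
The new signs are conditionally independent. By Hoeffding's inequality, the new bundle fails to be good with probability at most $e^{-w\zeta^2/32}$. With $w=O(\log s)$, all $s$ bundles are good except with probability at most $\zeta/6$.

Finally, apply Proposition 3 to the function that compares the average of the last bundle with $\alpha$. This function has a NAND formula of depth $O(\log w)$ by carry-save addition, so its noisy circuit has size $w^{O(1)}$. The complete circuit satisfies (3) with $\zeta/2$ in place of $\zeta$, and it has $O(sw)+w^{O(1)}=O(s\log s)$ gates. ∎
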